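\documentclass{amsproc}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
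\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\conj}{\mathrm{conj}}

\begin{document}

\title{On the $K$-theory of planar orders \\
and integral group rings of cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $A$ be an order, that is, a reduced commutative ring which is finite
and free over $\Z$, and let $B$ be the maximal order in $A \otimes \Q$.
The $K$-groups of $B$ are understood in terms of Galois cohomology, and
those of $A$ differ from them by the relative groups in the exact sequence
$$\cdots \to K_{q+1}(B) \to K_q(A,B) \to K_q(A) \to K_q(B) \to \cdots.$$
We call $A$ \emph{planar} if $\dim_{A/\m}(\m/\m^2) \leqslant 2$ for every
maximal ideal $\m$. Every order of the form $\Z[\alpha]$ is planar. In
particular, so is the group ring $\Z[C_n]$ of a cyclic group. In this
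paper, we extend Dedekind's formula for the class number of an order to
all higher $K$-groups of planar orders. For $\Z[C_n]$, we find the order
of every relative group in positive degree, and if $n$ is a power of an
odd prime, then we also determine the odd $K$-groups themselves.

To state the results, we write
$\zeta_R(s) = \prod_{\m}(1-|R/\m|^{-s})^{-1}$ for the zeta function of a
ring $R$ of finite type over $\Z$. The quotient $\zeta_A(s)/\zeta_B(s)$ is
a finite product of Euler factors and their inverses.

\begin{bigthm}\label{main}
Let $A$ be a planar order with maximal order $B$. The groups $K_q(A,B)$
with $q \geqslant 1$ are finite, and for every $r \geqslant 1$,
$$\frac{|K_{2r}(A,B)|}{|K_{2r-1}(A,B)|}
= [B:A]^{2r+1}\,\frac{\zeta_A(r+1)}{\zeta_B(r+1)}.$$
Moreover, $K_{2r-1}(A,B) = 0$ for all sufficiently large $r$.
\end{bigthm}

The odd groups need not vanish for small $r$; see
Remark~\ref{nonvanishing}. To put the theorem in a more familiar form, let
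$SK_{2r-1}(A)$ be the kernel of $K_{2r-1}(A) \to K_{2r-1}(B)$, and let
$d_A$ be the discriminant. Let $R_r(A)$ and $w_r(A)$ be the Borel
regulator and the order of the torsion subgroup of the image of
$K_{2r+1}(A)$ in $K_{2r+1}(B)$. Since $d_A = [B:A]^2d_B$, the exact
sequence above shows that the number
$$\frac{|K_{2r}(A)|}{|SK_{2r-1}(A)|} \cdot \frac{R_r(A)}{w_r(A)} \cdot
\frac{1}{|d_A|^{r+1/2}\,\zeta_A(r+1)}$$
is the same for $A$ and $B$. Its value for $B$ is the subject of
Lichtenbaum's conjecture. Thus, whenever that conjecture is known for $B$,
we obtain a class number formula for $\zeta_A(r+1)$.

\begin{bigthm}\label{cyclic}
Let $A = \Z[C_n]$, let $B = \prod_{d \mid n}\Z[\zeta_d]$, and let
$r \geqslant 1$. Then $K_{2r-1}(A,B) = 0$, and
$$|K_{2r}(A,B)| = \prod_{p \mid n}
p^{(2r+1)m(p^{\nu}-1)/(p-1)}\,\zeta_{\Fp[C_m]}(r+1)^{-\nu},$$
where, in the factor indexed by the prime $p$, we write $n = p^{\nu}m$
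with $m$ prime to $p$. In particular,
$K_{2r-1}(\Z[C_n]) \to K_{2r-1}(B)$ is injective and
$K_{2r}(\Z[C_n]) \to K_{2r}(B)$ is surjective.
\end{bigthm}

For $r = 1$, the injectivity is the classical theorem that
$SK_1(\Z[C_n]) = 0$; see~\cite{bassmilnorserre,oliver}. The next result is
a higher analogue of Higman's theorem that the units of finite order in
$\Z[C_n]$ are the elements of $\pm C_n$. A map
$f \colon \Z/p^{\nu} \to \Q_p/\Z_p$ is \emph{polynomial of degree at most}
$i$ if it is annihilated by the $(i+1)$th power of the operator that takes
$f(x)$ to $f(x+1)-f(x)$. We let $P_i(p^{\nu})$ be the finite group of such
maps that, in addition, satisfy $f(0) = 0$ and $f(ax) = a^if(x)$ for all
$a \in \Z_p^{\times}$.

\begin{bigthm}\label{odd}
If $p$ is an odd prime, $\nu \geqslant 1$, and $i \geqslant 2$, then
$$K_{2i-1}(\Z[C_{p^{\nu}}]) \cong
K_{2i-1}(\Z) \oplus \Z^{(p^{\nu}-1)/2} \oplus P_i(p^{\nu}).$$
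\end{bigthm}

For example, $P_i(p)$ is cyclic of order $p$. We do not determine the
group structure in even degrees. Also, as in Dedekind's formula, we obtain
the order of the absolute group $K_{2r}(A)$ only in combination with a
regulator.

Our starting point is Hesselholt's calculation~\cite{hesselholt} for the
cusp $A = k[t^a,t^b]$ with normalization $B = k[t]$, which was made
unconditional by Angeltveit~\cite{angeltveitcusp} and by Hesselholt and
Nikolaus~\cite{hncusp}. If $k$ is a finite field, then it shows that the
relative group is zero in odd degrees and is a group of big Witt vectors
of order $[B:A]^{2r+1}$ in degree $2r$. That calculation relies on the
ground field and on the grading, and an order has neither.

Here is an outline of the proofs. As in~\cite{hesselholt}, the theorems of
McCarthy~\cite{mccarthy} and of Geisser and Hesselholt~\cite{gh} reduce
the $p$-primary part of the problem to topological cyclic homology, and
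hence, to the relative syntomic complexes $\Z_p(i)(A,B)$ of Bhatt, Morrow,
and Scholze~\cite{bms}. We replace the missing grading by the $\m$-adic
filtration. The Frobenius multiplies filtration degrees by $p$, and an
Artin--Rees argument shows that it can be discarded without changing the
Euler characteristic. What remains is a calculation with discriminants.
Next, we show that the relative complexes are concentrated in degrees $2$
and $3$, and that the groups in degree $3$ are generated, modulo $p$ and
under multiplication by $v_1$, in weights at most $p+2$. This gives
Theorem~\ref{main}. It also reduces Theorem~\ref{cyclic} to a question
about the \'etale cohomology of a $p$-adic disc, which we answer by
evaluating Hilbert symbols. Theorem~\ref{odd} then follows from a study of
the assembly map.

Several ideas come from earlier work on finite rings. The use of
filtrations goes back to Brun~\cite{brun} and to
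Angeltveit~\cite{angeltveitwitt}, who found the ratio of the orders of
consecutive $K$-groups of $\Z/p^n$. Antieau, Krause, and
Nikolaus~\cite{akndelta,akn} developed filtered prismatic cohomology and
proved that the even $K$-groups of $\Z/p^n$ vanish in high degrees. The
last part of Theorem~\ref{main} is modeled on their theorem; compare also
the calculations modulo $(p,v_1)$ in~\cite{hls}. The vanishing of the
Frobenius on $F^w/F^{pw}$ also underlies the syntomic logarithm of Flach,
Krause, and Morin~\cite{fkm}.

As for orders, finiteness theorems were proved by Kuku~\cite{kuku}, and
the theory of $K_1$ and $K_2$ of group rings is presented
in~\cite{oliver}. For $n = p$ a prime, work of Krause and Nikolaus and of
Land and Tamme~\cite{landtamme} relates the relative groups in
Theorem~\ref{cyclic} to the $K$-theory of
$\tau_{\geqslant 0}\Z^{tC_p} \simeq \THH(\Fp)$, which was evaluated by
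Bay{\i}nd{\i}r and Moulinos~\cite{bayindirmoulinos}. The assembly map for
$C_p$ was analyzed in~\cite{hnhandbook}, and
Section~\ref{assemblysection} follows that analysis.

\section{Syntomic cohomology}\label{syntomicsection}

In this section, we collect the facts about syntomic cohomology that we
need. We fix a prime $p$. Topological Hochschild homology and its variants
are $p$-completed, quotients of complexes by $p$ are derived, and the
cohomology of a ring with coefficients in $\mu_p^{\otimes i}$ is \'etale
cohomology.

Let $R$ be a quasisyntomic ring, for instance, a $p$-complete noetherian
local complete intersection. We write $\Delta_R\{i\}$ for its
Nygaard-completed prismatic cohomology with $i$th Breuil--Kisin twist,
$N^j\Delta_R\{i\}$ for the Nygaard filtration, and $\cN^j(R)$ for the
$j$th graded piece, which does not depend on $i$. By~\cite{bms}, the
spectra $\THH(R)$, $\TC^-(R)$, $\TP(R)$, and $\TC(R)$ have complete
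motivic filtrations, whose $i$th graded pieces are the $2i$-fold shifts of
$\cN^i(R)$, $N^i\Delta_R\{i\}$, $\Delta_R\{i\}$, and
$$\Z_p(i)(R) = \operatorname{fib}\bigl(\can - \varphi \colon
N^i\Delta_R\{i\} \to \Delta_R\{i\}\bigr).$$
We put $\Fp(i) = \Z_p(i)/p$. The complex $\Z_p(0)(R)$ is \'etale
cohomology, and $\Z_p(i)(R) = 0$ for $i < 0$. If $k$ is a perfect field of
characteristic $p$, then $N^j\Delta_k = p^jW(k)$ and $\Z_p(i)(k) = 0$ for
$i \geqslant 1$. We will use the following results.

\begin{enumerate}
\item[(S1)] There is a natural fiber sequence
$\cN^j(R) \to \Phi_j(R) \to \Phi_{j-1}(R)$, where $\Phi_j(R)$ has a
natural finite filtration whose graded pieces are the $p$-completions of
$\Lambda^lL_{R/\Z_p}[-l]$ for $0 \leqslant l \leqslant j$
\cite[Remark~5.5.8]{bhattlurie}.

\item[(S2)] If $R$ is an $\Fp$-algebra, then the twists are trivial, and
$\Delta_R/p$ is the Hodge completion of the derived de~Rham complex
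$L\Omega_R$. The cofiber of $p \colon N^{j-1}\Delta_R \to N^j\Delta_R$ is
the $j$th step of its Hodge filtration. The divided Frobenius
$\varphi_j \colon N^j\Delta_R \to \Delta_R$ reduces modulo $p$ to an
equivalence of $\cN^j(R)$ with the $j$th step $\Fil_j^{\conj}L\Omega_R$ of
the conjugate filtration. In particular, the complex of $R$-modules
$\cN^j(R)$ has a finite filtration with graded pieces
$\Lambda^lL_{R/\Fp}[-l]$ for $0 \leqslant l \leqslant j$
\cite[Section~8]{bms}.

\item[(S3)] There is a class $v_1 \in H^0(\Fp(p-1)(\Z_p))$ whose image in
$\Delta_R\{p-1\}/p$, for $R$ quasiregular semiperfectoid, generates the
image of $I\Delta_R\{p-1\}$, where $I$ is the prismatic ideal. For every
$R$, the \'etale comparison map
$$\textstyle \bigoplus_i \Fp(i)(R) \to
\bigoplus_i R\Gamma(R[1/p],\mu_p^{\otimes i})$$
exhibits its target as the localization of its source at $v_1$
\cite[Theorem~8.5.1]{bhattlurie}, \cite[Sections~2 and~5]{bhattmathew}.

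\item[(S4)] If $R$ is regular and $p$-torsion free, then
$H^n(\Fp(i)(R)) \to H^n(R[1/p],\mu_p^{\otimes i})$ is bijective for
$n < i$ and injective for $n = i$ \cite[Theorem~1.8]{bhattmathew}.
\end{enumerate}

\begin{lemma}\label{vone}
Let $R$ be a $p$-torsion free quasisyntomic ring and let $i \geqslant 0$.
\begin{enumerate}
\item[{\rm (1)}] The complex $\Fp(i)(R)$ is concentrated in non-negative
degrees, and multiplication by $v_1$ is injective on $H^0(\Fp(i)(R))$.
\item[{\rm (2)}] The map
$\varphi \colon N^{i+1}\Delta_R\{i\}/p \to \Delta_R\{i\}/p$ factors through
the multiplication
$v_1 \colon \Delta_R\{i-p+1\}/p \to \Delta_R\{i\}/p$.
\item[{\rm (3)}] The image of $v_1$ in $H^0(\Delta_{\Z_p}\{p-1\}/p)$ lifts
to a class $\tilde{v} \in H^0(N^p\Delta_{\Z_p}\{p-1\}/p)$ that maps to a
generator of $N^p\Delta_{\Fp}/p = p^p\Z_p/p^{p+1}\Z_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R$ is $p$-torsion free and quasiregular semiperfectoid. We
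choose a map $R_0 \to R$ from a perfectoid ring and a generator $\xi$ of
$N^1\Delta_{R_0}$. Then $I$ is generated by $\varphi(\xi)$, which is
congruent to $\xi^p$ modulo $p$. By~\cite[Theorems~7.1 and~7.2]{bms}, the
complexes $N^j\Delta_R$ are discrete, and
$\xi \colon \cN^{j-1}(R) \to \cN^j(R)$ is injective with cokernel
$p$-completely flat over $R$, and hence, $p$-torsion free. It follows that
$N^j\Delta_R/p \to \Delta_R/p$ is injective and that $\xi$ is a
non-zero-divisor in $\Delta_R/p$. By~(S3), the class $v_1$ is a unit times
$\xi^p$ once the twist is trivialized. So it is a non-zero-divisor and
lifts uniquely to $N^p$. Moreover, $\varphi$ takes $N^{i+1}\Delta_R\{i\}$
into $I\Delta_R\{i\}$, and therefore, is uniquely divisible by $v_1$
modulo $p$ on this subgroup. Quasisyntomic descent now gives~(1), (2), and
the class $\tilde{v}$. The last claim can be checked using
$\Z_p \to \cO_{\Cp} \to \overline{\mathbb{F}}_p$, under which $\xi$ maps
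to $p$ times a unit.
\end{proof}

\section{Filtered rings}\label{filteredsection}

In this section, we filter the complexes above by powers of the maximal
ideal. The result is a special case of the theory in~\cite{akndelta}. We
give a direct construction by the descent method of Liu and
Wang~\cite{liuwang}, since we also need a finiteness statement.

\begin{definition}
A filtered ring is \emph{admissible} if it is a finite product of complete
noetherian local rings $(R,\m)$ with finite residue fields of
characteristic $p$, each filtered by $F^wR = \m^{\lceil w/a \rceil}$ for
some integer $a \geqslant 1$, such that $\gr R$ is a complete
intersection.
\end{definition}

We put $F^w = F^0$ for $w < 0$. The Rees algebra
$\mathcal{R} = \bigoplus_{w \in \Z}F^wR$ is noetherian, and
$\mathcal{R}/t = \gr R$, where $t$ is the element $1$ in weight $-1$.

\begin{prop}\label{filtration}
Let $R$ be an admissible filtered ring and let $G = \gr R$. The objects
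$\Delta_R\{i\}$ are represented by cochain complexes, filtered by
subcomplexes $F^wN^j\Delta_R\{i\}$, such that $F^0N^j\Delta_R\{i\}$
represents $N^j\Delta_R\{i\}$. The filtration $F$ is complete and
multiplicative, and has the following properties.
\begin{enumerate}
\item[{\rm (1)}] The map $\varphi$ takes $F^wN^i\Delta_R\{i\}$ into
$F^{pw}\Delta_R\{i\}$.
\item[{\rm (2)}] The complex $\gr^wN^j\Delta_R\{i\}$ is the direct summand
of $N^j\Delta_G$ of weight $w$. The projections $\pr_w$ onto these
summands commute with $\can$, and
$\pr_w \circ\, \varphi = \varphi \circ \pr_{w/p}$, where the right-hand
side is zero if $p$ does not divide $w$. The summand of weight $0$ is
$N^j\Delta_{R/F^1R}$.
\item[{\rm (3)}] The total cohomology of $\gr^w\cN^j(R)$ is finite, and
$\bigoplus_{w \in \Z}H^*(F^w\cN^j(R))$ is a finitely generated
$\mathcal{R}$-module.
\end{enumerate}
Given a map of admissible filtered rings, the complexes may be chosen so
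that it induces a map that preserves all of this structure.
\end{prop}

\begin{proof}
We choose elements $z_1,\dots,z_s$ of $R$ and weights $a_l \geqslant 1$
with $z_l \in F^{a_l}R$ such that their classes generate every factor of
$G$ over its residue field. Given a map $R \to R'$, we include the images
of these elements among those chosen for $R'$. Let $\Sph[z]$ be the
spherical monoid ring on $z_1,\dots,z_s$, filtered by weight, and consider
the cosimplicial filtered cyclotomic $\mathbb{E}_{\infty}$-ring
$$X^n = \THH(F^*R/\,\Sph[z]^{\otimes(n+1)}).$$
We refer to~\cite[Section~11.1]{bms} for the relative Frobenius and
to~\cite[Appendix~A]{ammn} for filtered cyclotomic spectra. The Frobenius
maps $F^wX^n$ to $(F^{pw}X^n)^{tC_p}$.

The filtration of $X^n$ is complete. Indeed, the homotopy groups of
$\bigoplus_wF^wX^n/p$ are those of
$\THH(\mathcal{R}/\Sph[t] \otimes \Sph[z]^{\otimes(n+1)})/p$. These are
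finitely generated over $\mathcal{R}$, because the same holds for
$\THH(\mathcal{R})/p$ by~\cite{dundasmorrow}, the ring $\mathcal{R}$ being
noetherian and $F$-finite modulo $p$. If $M$ is a finitely generated
graded $\mathcal{R}$-module, then the $M_w$ are profinite, and the image
of $M_{w'}$ in $M_w$ tends to zero as $w' \to \infty$. So the derived
limit of the tower $(M_w)$ vanishes.

The associated graded of $X^n$ is $\THH(G/\Sph[z]^{\otimes(n+1)})$. On a
factor with residue field $k$, its quotient by the B\"okstedt element is
the Hochschild homology of $G$ over $k[z]^{\otimes(n+1)}$. This is
concentrated in even degrees, since $G$ is the quotient of this polynomial
ring by a regular sequence. Hence, $\gr X^n$ is even, and by completeness,
so is every $F^wX^n$. We define $F^wN^j\Delta_R\{i\}$ to be the complex
associated with the cosimplicial abelian group
$$\pi_{2i}\bigl((\tau_{\geqslant 2j}F^wX^{\bullet})^{t\T}\bigr).$$
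By evenness, these are subcomplexes of the one with $w = j = 0$, and the
filtration is complete. For $j = i$, the group is
$\pi_{2i}((F^wX^{\bullet})^{h\T})$, and this gives~(1).

The cosimplicial ring $F^0X^{\bullet}$ is the \v{C}ech nerve of
$\THH(R) \to \THH(R/\Sph[z])$. This map is evenly faithfully flat, so its
\v{C}ech nerve calculates the even filtrations, and these agree with the
motivic filtrations for quasisyntomic rings~\cite{hrw}; see
also~\cite{akndelta}. This identifies the terms with $w = 0$. The same
applies to $G$, for which the \v{C}ech nerve is
$\bigoplus_w\gr^wX^{\bullet}$, and~(2) follows.

In particular, $\bigoplus_w\gr^w\cN^j(R) = \cN^j(G)$. By~(S2), the total
cohomology of this complex is a finitely generated graded $G$-module, so
it is finite in each weight. Let $M$ be the $\mathcal{R}$-module in~(3).
Then $M/tM$ is a submodule of $H^*(\cN^j(G))$, and hence, is finitely
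generated. Moreover, $M_w$ is the limit of the finite groups
$H^*(F^w\cN^j(R)/F^{w'}\cN^j(R))$. By successive approximation,
homogeneous lifts of generators of $M/tM$ therefore generate $M$.
\end{proof}

We write $F^w\Z_p(i)(R)$ for the fiber of $\can - \varphi$ on $F^w$. If
$i \geqslant 1$, then $\gr^0\Z_p(i)(R) = 0$, so
$F^1\Z_p(i)(R) \simeq \Z_p(i)(R)$.

\section{The Euler characteristic}\label{eulersection}

In this section and the next, $(A,\m,k)$ is a \emph{local planar order},
by which we mean a reduced local ring, finite and free over $\Z_p$, with
$\dim_k(\m/\m^2) \leqslant 2$. We let $B = \prod B_l$ be its
normalization and $\bar{B}$ the product of the residue fields of $B$. For
a functor $E$, we write $E(A,B)$ for the fiber of $E(A) \to E(B)$. If $C$
is a complex with finite total cohomology, then we put
$\chi(C) = \prod_n|H^n(C)|^{(-1)^n}$.

By Cohen's structure theorem, $A = P/(f)$ with $P$ a complete regular
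local ring of dimension two. Let $\pi_l \in B_l$ be a uniformizer, write
$\m B_l = \pi_l^{e_l}B_l$, and choose a common multiple $a$ of the $e_l$.
We set
$$F^wP = \m_P^{\lceil w/a \rceil}, \qquad F^wA = \m^{\lceil w/a \rceil},
\qquad F^wB_l = \pi_l^{\lceil we_l/a \rceil}B_l.$$
Then $\gr P = k[x,y]$ and $\gr A = k[x,y]/(f_0)$, where $f_0$ is the
initial form of $f$, and $\gr B_l$ is a polynomial ring in one variable.
So $P \to A \to B$ are maps of admissible filtered rings. Since
$F^{w+a}B = \m F^wB$ for $w \geqslant 0$, the Rees algebra of $B$ is
finite over that of $A$.

\begin{lemma}\label{discriminant}
The complex $\cN^j(A,B)$ has finite total cohomology, and
$\chi(\cN^j(A,B))$ is equal to $[B:A]^{-1}$ for $j = 0$ and to
$[B:A]^{-2}$ for $j \geqslant 1$.
\end{lemma}

\begin{proof}
By~(S1), it suffices to prove this with $\Lambda^jL_{-/\Z_p}[-j]$ in place
of $\cN^j$. The case $j = 0$ is clear, so let $j \geqslant 1$. Let $R$ be
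$A$ or $B$. It is a finite flat complete intersection over $\Z_p$ and is
generically \'etale. So $L_{R/\Z_p}$ is the cone of a map
$M \colon R^c \to R^c$ such that $\det M$ is a unit in $R[1/p]$, and
$\Lambda^jL_{R/\Z_p}[-j]$ is the complex
$$\Gamma^j(R^c) \to \Gamma^{j-1}(R^c) \otimes \Lambda^1(R^c) \to \cdots
\to \Lambda^j(R^c)$$
that begins in degree $0$. For the generic matrix $M$ over $\Z$, this
complex is acyclic where $\det M \neq 0$, so its determinant is an integer
power of $\det M$, up to sign. To find the exponent, we specialize to
$M = \operatorname{diag}(d,1,\dots,1)$, for which the complex is
quasi-isomorphic to $d \colon R \to R$ in degrees $0$ and $1$. Hence,
$$\chi(\Lambda^jL_{R/\Z_p}[-j]) = |R/(\det M)|^{-1}.$$
By a theorem of Tate~\cite[Appendix]{mazurroberts}, the Jacobian
determinant $\det M$ generates the Dedekind different of $R$. So
$|R/(\det M)|$ is the index in $\Z_p$ of the discriminant ideal of $R$.
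The discriminants of $A$ and $B$ differ by the factor $[B:A]^2$.
\end{proof}

\begin{lemma}\label{window}
Let $C = F^1C$ and $C' = F^1C'$ be complexes with complete decreasing
filtrations, all of whose graded pieces have finite total cohomology.
Suppose that the following hold.
\begin{enumerate}
\item[{\rm (1)}] For every $w \geqslant 1$, the filtered complexes
$F^wC/F^{pw}C$ and $F^wC'/F^{pw}C'$ are isomorphic.
\item[{\rm (2)}] There is an integer $c \geqslant 1$ such that
$H^*(F^{w+c}C') \to H^*(F^wC')$ is zero for all large $w$.
\end{enumerate}
Then $C$ and $C'$ have finite total cohomology, and $\chi(C) = \chi(C')$.
\end{lemma}

\begin{proof}
In the spectral sequence of either filtered complex, the term $E_{c+1}^w$
of weight $w > c$ is the image of
$$H^*(F^w/F^{w+c+1}) \to H^*(F^{w-c}/F^{w+1}).$$
Consider $C'$ and a large $w$. The boundary of a class in the source dies
in $H^*(F^{w+1})$. So the image of the class in $H^*(\gr^w)$ lifts to
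$H^*(F^w)$, and this lift dies in $H^*(F^{w-c})$. Thus
$E_{c+1}^w(C') = 0$. Since $w+c+1 \leqslant p(w-c)$ for large $w$, we
conclude from~(1) that $E_{c+1}^w(C) = 0$ as well. Both $E_{c+1}$-terms
are therefore finite. By completeness, both spectral sequences converge
strongly, and in both cases, the cohomology is finite and has the same
Euler characteristic as the $E_{c+1}$-term.

Let $W$ be large. The Euler characteristic of
$\bigoplus_{w \leqslant W}E_{c+1}^w$ is that of
$\bigoplus_{w \leqslant W}E_1^w$, corrected by the orders of the images of
the differentials $d_1,\dots,d_c$ that go from a weight at most $W$ to a
weight greater than $W$. The $E_1$-terms for $C$ and $C'$ agree by~(1).
The images in question are determined by the filtered complex
$F^{W-2c}/F^{W+2c+1}$, so they also agree by~(1).
\end{proof}

\begin{prop}\label{euler}
For $i \geqslant 1$, the complex $\Z_p(i)(A,B)$ has finite total
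cohomology, is concentrated in degrees $\geqslant 2$, and satisfies
$$\chi(\Z_p(i)(A,B)) = [B:A]^{2i-1}\,[\bar{B}:k]^{-i}.$$
\end{prop}

\begin{proof}
Let $Q = (\Delta\{i\}/N^i\Delta\{i\})(A,B)$. We apply Lemma~\ref{window}
to the fibers $C$ and $C'$ of the two maps
$$\can - \varphi,\ \can \colon F^1N^i\Delta\{i\}(A,B) \to
F^1\Delta\{i\}(A,B).$$
Thus $C \simeq \Z_p(i)(A,B)$ and $C' \simeq F^1Q[-1]$. Condition~(1) and
the finiteness of the graded pieces follow from
Proposition~\ref{filtration}.

The filtered complex $Q$ is an iterated extension of the $\cN^j(A,B)$ with
$0 \leqslant j < i$, and condition~(2) is preserved by extensions. So it
suffices to verify it for $\cN^j(A,B)$. By
Proposition~\ref{filtration}~(3), the module
$M = \bigoplus_wH^*(F^w\cN^j(A,B))$ is finitely generated over the Rees
algebra of $A$. Hence, its $t$-power torsion is annihilated by some $t^c$,
and the image of $M_w$ in $M_0$ lies in an arbitrarily high power of $\m$
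times $M_0$ when $w$ is large. But $M_0$ is finite by
Lemma~\ref{discriminant}. So $M_w$ is $t$-power torsion for large $w$,
which proves~(2).

By Lemma~\ref{discriminant}, we have $\chi(Q) = [B:A]^{-(2i-1)}$. The
complex $\gr^0Q$ is the fiber of $W_i(k) \to W_i(\bar{B})$, so
$\chi(\gr^0Q) = [\bar{B}:k]^{-i}$. The formula follows, since
$\chi(C') = \chi(\gr^0Q)/\chi(Q)$.

Finally, since $A[1/p] = B[1/p]$, we know from~(S3) that every class in
$H^*(\Fp(i)(A,B))$ is annihilated by a power of $v_1$. By
Lemma~\ref{vone}~(1), the complex $\Fp(i)(A,B)$ is concentrated in
non-negative degrees, and its group in degree $0$ is contained in
$H^0(\Fp(i)(A))$, which has no $v_1$-power torsion. So $\Fp(i)(A,B)$ is
concentrated in degrees $\geqslant 1$. This implies that the finite
$p$-groups $H^n(\Z_p(i)(A,B))$ with $n \leqslant 1$ have no $p$-torsion,
and hence, are zero.
\end{proof}

\section{The top cohomology group}\label{topsection}

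In this section, we study the cohomology in degree $3$. We begin with a
calculation in characteristic $p$.

\begin{lemma}\label{planecurve}
Let $S = k[x,y]$ and $G = S/(g)$, where $g \neq 0$. The complexes
$N^j\Delta_G$ and $N^j\Delta_S$ are concentrated in degrees $\leqslant 2$,
and $N^j\Delta_{k[x]}$ is concentrated in degrees $\leqslant 1$. The group
$H^2(\Delta_G/p)$ is generated
\begin{enumerate}
\item[{\rm (1)}] by $\can H^2(N^i\Delta_G/p)$, if $i \leqslant 2$;
\item[{\rm (2)}] by $\can H^2(N^i\Delta_G/p)$ and the image of
$H^2(\Delta_S/p)$, if $i \leqslant p+2$;
\item[{\rm (3)}] by $\can H^2(N^{i+1}\Delta_G/p)$ and
$\varphi_{i-p}H^2(N^{i-p}\Delta_G/p)$, if $i \geqslant p+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $L_{G/\Fp}$ is the cone of a map $G \to G^2$, the complexes
$\Lambda^lL_{G/\Fp}[-l]$ lie in degrees $\leqslant 2$. The first claim for
$G$ follows from~(S2) and completeness, and the other two rings are
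treated in the same way. It then follows from~(S2) that the cokernel of
$\can \colon H^2(N^j\Delta_G/p) \to H^2(\Delta_G/p)$ is
$H^2(L\Omega_G/\Fil^j)$, where $\Fil^j$ is the Hodge filtration. It also
follows that $\varphi_jH^2(N^j\Delta_G/p)$ is the image of
$H^2(\Fil_j^{\conj}L\Omega_G)$.

By~\cite[Section~3.3]{bhatt}, the relative derived de~Rham complex
$L\Omega_{G/S}$ is the divided power envelope $D$ of $(g) \subset S$,
placed in degree $0$. Its Hodge filtration is the divided power
filtration, and $\Fil_l^{\conj}D$ contains the divided powers
$\gamma_s(g)$ with $s < p(l+1)$. Let $S_{\bullet} \to G$ be a simplicial
resolution by polynomial $S$-algebras. The inclusions of complexes
$$\Omega^*_{S_{\bullet}/S} \wedge dx\,dy \subset \Omega^*_{S_{\bullet}/k}$$
define a map $D[-2] \to L\Omega_G$. It preserves the Hodge and conjugate
filtrations, up to a shift by $2$, since these are the termwise stupid and
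canonical truncations. Modulo $\Fil^j$, its cone is an iterated extension
of quotients of $D$ placed in degrees $0$ and $1$. Therefore,
$H^2(L\Omega_G/\Fil^j)$ is generated by the classes
$$h\,\gamma_s(g)\,dx\,dy, \qquad h \in S, \quad
0 \leqslant s \leqslant j-3,$$
and such a class comes from $H^2(\Fil_l^{\conj}L\Omega_G)$ with
$l = 2 + \lfloor s/p \rfloor$.

If $j \leqslant 2$, then there are no generators. If $j \leqslant p+2$,
then $s < p$, and the generators come from $S$. If $j = i+1$ with
$i \geqslant p+3$, then
$l \leqslant 2 + \lfloor (i-2)/p \rfloor \leqslant i-p$.
\end{proof}

\begin{prop}\label{top}
Let $A = P/(f)$ be a local planar order with normalization $B$, and let
$i \geqslant 1$.
\begin{enumerate}
\item[{\rm (1)}] The complexes $\Z_p(i)(A)$ and $\Z_p(i)(B)$ are
concentrated in degrees $\leqslant 3$ and $\leqslant 2$, respectively, and
$H^3(\Fp(i)(A)) = 0$ for $i \leqslant 2$.
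\item[{\rm (2)}] If $i \geqslant p+3$, then
$v_1 \colon H^3(\Fp(i-p+1)(A)) \to H^3(\Fp(i)(A))$ is surjective.
\item[{\rm (3)}] The map $H^3(\Fp(i)(P)) \to H^3(\Fp(i)(A))$ is
surjective.
\end{enumerate}
\end{prop}

\begin{proof}
If the graded pieces of a complete filtered complex lie in degrees
$\leqslant n$, then so does the complex. By
Proposition~\ref{filtration}~(2) and Lemma~\ref{planecurve}, this gives
the bounds in~(1). It also shows that $H^3(\Fp(i)(A))$ is the cokernel of
$$\can - \varphi \colon H^2(N^i\Delta_A\{i\}/p) \to H^2(\Delta_A\{i\}/p),$$
and likewise with $F^1$ applied to both complexes. By passing to cones, we
further obtain the following principle. Consider a map of complete
filtered complexes whose graded pieces lie in degrees $\leqslant 2$. If it
is surjective on $H^2$ of every graded piece, then it is surjective on
$H^2$.

We first apply the principle to the map
$$F^1N^i\Delta_A\{i\}/p \,\oplus\, F^1\Delta_P\{i\}/p \to
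F^1\Delta_A\{i\}/p$$
given by $\can - \varphi$ and by $P \to A$. In positive weights, $\varphi$
is zero on the graded pieces. So Lemma~\ref{planecurve}~(2) proves~(3) for
$i \leqslant p+2$. If we omit the second summand and use
Lemma~\ref{planecurve}~(1), then we obtain the last claim in~(1).

Next, let $i \geqslant p+3$, and define
$$\psi \colon N^{i-p}\Delta_A\{i-p+1\}/p \to \Delta_A\{i\}/p, \qquad
\psi(z) = \varphi(\tilde{v}z),$$
with $\tilde{v}$ as in Lemma~\ref{vone}~(3). This is a filtered map if we
give its source the filtration whose $w$th step is
$F^{\lceil w/p \rceil}$. On the graded pieces, $\tilde{v}$ acts through
its image in $N^p\Delta_k/p$, which is a unit times $p^p$. So $\psi$
induces a unit times $\varphi_i \circ p^p = \varphi_{i-p}$. By
Lemma~\ref{planecurve}~(3) and the principle,
$H^2(\Delta_A\{i\}/p)$ is generated by the classes $\psi(z)$ and the
classes $\can(z')$ with $z' \in H^2(N^{i+1}\Delta_A\{i\}/p)$. In the
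cokernel of $\can - \varphi$, we have
$$\psi(z) = \can(\tilde{v}z) = v_1\can(z), \qquad
\can(z') = \varphi(z'),$$
and $\varphi(z')$ is divisible by $v_1$ by Lemma~\ref{vone}~(2). This
proves~(2), and the remaining cases of~(3) follow by induction on $i$.
\end{proof}

\begin{cor}\label{monogenic}
If $P = W[[x]]$ with $W = W(k)$, then $H^3(\Fp(i)(A)) = 0$ for all
$i \geqslant 1$.
\end{cor}

\begin{proof}
By Proposition~\ref{top} and~(S4), it suffices to prove that
$H^3(P[1/p],\mu_p^{\otimes i}) = 0$. Let $E = W[1/p](\mu_p)$ and
$P' = \cO_E[[x]]$. As $[E : W[1/p]]$ is prime to $p$, it is enough to show
that $H^3(P'[1/p],\Z/p) = 0$.

The ring $P'$ is henselian along its special fiber
$Y = \operatorname{Spec}k[[x]]$, so this group is calculated by the
cohomology of $Y$ with coefficients in the sheaves $M^q$ of nearby cycles
modulo $p$. Since $P'$ is ind-smooth over $\cO_E$ by Popescu's theorem,
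these sheaves are described by~\cite[Corollary~1.4.1]{blochkato}. The
absolute ramification index of $E$ is $p-1$, and in this case, the result
is that $M^q$ has a finite filtration whose graded pieces are
$\Omega^q_{Y,\log}$, $\Omega^{q-1}_{Y,\log}$, and copies of
$\Omega^{q-1}_Y$. So $M^q = 0$ for $q \geqslant 3$. The scheme $Y$ has
$p$-cohomological dimension at most one, and hence, the group in question
is $H^1(Y,M^2)$. This vanishes, because $H^1(Y,\Omega^1_Y) = 0$ and
$H^1(Y,\Omega^1_{Y,\log}) = \operatorname{Br}(k[[x]])[p] = 0$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofsection}

We first translate the results above into statements about $K$-groups.

\begin{prop}\label{ktheory}
Let $A$ be a local planar order. For $r \geqslant 1$,
$$\begin{aligned}
K_{2r}(A,B) &\cong H^2(\Z_p(r+1)(A,B)) \oplus
K_{2r+1}(\bar{B})/K_{2r+1}(k), \\
K_{2r-1}(A,B) &\cong H^3(\Z_p(r+1)(A,B)).
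\end{aligned}$$
\end{prop}

\begin{proof}
Let $\tilde{K}$ be the fiber of $K(A,B) \to K(k,\bar{B})$, and choose an
ideal $\mathfrak{c} = p^NB$ contained in $\m$. Then $\tilde{K}$ is built
from the birelative spectrum $K(A,B,\mathfrak{c})$ and the relative
spectra of the nilpotent extensions $A/\mathfrak{c} \to k$ and
$B/\mathfrak{c} \to \bar{B}$. These three spectra vanish after inverting
$p$, the first by~\cite{charney} and the others by~\cite{weibelnk}. After
$p$-completion, they agree with their counterparts in topological cyclic
homology by~\cite{gh} and~\cite{mccarthy}.

The \'etale cohomology of a henselian local ring is that of its residue
field, and $\Z_p(i)(k,\bar{B}) = 0$ for $i \geqslant 1$. So the
$p$-completion of $\tilde{K}$ has a complete filtration with graded pieces
$\Z_p(i)(A,B)[2i]$ for $i \geqslant 1$. By Propositions~\ref{euler}
and~\ref{top}~(1), the $i$th piece has finite homotopy groups, which are
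concentrated in degrees $2i-2$ and $2i-3$. These ranges are disjoint, so
they are the homotopy groups of the $p$-completion. Since they are finite,
the $p$-primary torsion groups $\pi_q\tilde{K}$ have no non-zero divisible
subgroups and are finite themselves. Hence, $\tilde{K}$ is $p$-complete.

Finally, by Quillen's calculation for finite fields,
$K_{2r-1}(k,\bar{B}) = 0$, and $K_{2r}(k,\bar{B})$ is the cokernel of the
injective map $K_{2r+1}(k) \to K_{2r+1}(\bar{B})$. Its order is prime to
$p$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The map $A \to B$ becomes an isomorphism upon inverting $[B:A]$. By the
localization and excision theorems of~\cite{thomason}, the spectrum
$K(A,B)$ is therefore the product of the corresponding spectra for the
completions of $A$ at its finitely many singular maximal ideals. The
right-hand side of the formula decomposes in the same way. So we may
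assume that $A$ is a local planar order.

Let $i = r+1$, and let $q$ and $q_l$ be the orders of the residue fields
of $A$ and $B_l$. By Propositions~\ref{euler} and~\ref{ktheory}, the
groups are finite, and
$$\frac{|K_{2r}(A,B)|}{|K_{2r-1}(A,B)|}
= \frac{[B:A]^{2i-1}}{[\bar{B}:k]^i} \cdot \frac{\prod_l(q_l^i-1)}{q^i-1}
= [B:A]^{2i-1}\,\frac{\prod_l(1-q_l^{-i})}{1-q^{-i}},$$
which is the stated formula.

To prove the vanishing, let $V_i = H^3(\Fp(i)(A,B))$. This is the
reduction modulo $p$ of the finite $p$-group $K_{2i-3}(A,B)$, and there is
an exact sequence
\begin{equation}\label{topsequence}
H^2(\Fp(i)(A)) \to H^2(\Fp(i)(B)) \to V_i \to H^3(\Fp(i)(A)) \to 0.
\end{equation}
If $i \geqslant p+3$, then multiplication by $v_1$ from weight $i-p+1$ is
surjective onto the second term by~(S4) and onto the fourth term by
Proposition~\ref{top}~(2). So it is surjective onto $V_i$. Thus
$\bigoplus_{i \geqslant 2}V_i$ is a finitely generated $\Fp[v_1]$-module.
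It is torsion by~(S3), and hence, it is finite.
\end{proof}

\begin{remark}\label{nonvanishing}
Let $p$ be odd and let $A = \Z_p[p^2\zeta_p] \subset B = \Z_p[\zeta_p]$.
The group $K_2(A)$ is generated by symbols, and every unit in $A$ is the
product of a unit in $\Z_p$ and a $p$th power in $B$. Since
$H^2(\Q_p,\mu_p^{\otimes 2}) = 0$, the Hilbert symbol of order $p$
vanishes on $K_2(A)$. It does not vanish on $K_2(B)$, so
$K_1(A,B) \neq 0$.
\end{remark}

\section{Hilbert symbols}\label{symbolsection}

In this section, we prove Theorem~\ref{cyclic}. Let $W = W(k)$ with $k$
finite, let $E = W[1/p](\mu_p)$, and let $P' = \cO_E[[x-1]]$. We write
$$E[x]/(x^{p^{\nu}}-1) = \textstyle\prod_yE_y$$
as a product of fields, and we let $\zeta_y \in E_y$ be the image of $x$.
If $\zeta_y$ has order $p^l$, then we say that $y$ has level $l$. There is
one $y$ of level $0$. Those of level $l \geqslant 1$ have degree $p^{l-1}$
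over $E$, and they correspond bijectively to the primitive $p$th roots of
unity $\zeta_y^{p^{l-1}} \in E$.

\begin{prop}\label{hilbert}
The Galois symbol
$K_2(P') \to \bigoplus_yH^2(E_y,\mu_p^{\otimes 2})$ is surjective.
\end{prop}

\begin{proof}
Each summand is cyclic of order $p$. The symbols of units in $\cO_E$
generate the summand of level $0$, and the symbols $\{x,u\}$ with
$u \in P'^{\times}$ vanish there. So it suffices to show that the latter
symbols generate the sum of the remaining summands, and we only consider
$y$ of level $l \geqslant 1$ from now on.

The extension $E_y(\zeta_y^{1/p})$ is cyclotomic. By local class field
theory, a unit in $E_y$ acts on $\mu_{p^{\infty}}$ through the inverse of
its norm to $\Q_p$. So, for a suitable choice of generator of the summand
indexed by $y$, the image of $\{x,u\}$ in this summand is
$$\lambda_y(u) = p^{-l}\bigl(N_{E_y/\Q_p}(u(\zeta_y)) - 1\bigr) \bmod p.$$
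We must show that if $\sum_yc_y\lambda_y = 0$ with $c_y \in \Fp$, then all
$c_y$ are zero.

If $p = 2$, then we first take $u \in W^{\times}$ with norm congruent to
$3$ modulo $4$. Then $\lambda_y(u)$ is $1$ in level $1$ and $0$ in higher
levels, so $c_y = 0$ in level $1$. In all other cases, for a principal
unit $u$, we have
$$\lambda_y(u) = p^{-l}\Tr_{E_y/\Q_p}(\log u(\zeta_y)) \bmod p.$$
The trace of $\zeta_y^s$ to $E$ is $p^{l-1}\zeta_y^s$ if
$\zeta_y^s \in \mu_p$, and is zero otherwise. For $s \geqslant 1$, we
define
$$\hat{c}(s) = \sum_{y \,:\, \zeta_y^s \in \mu_p}c_y\zeta_y^s
\;\in\; \Z_p[\mu_p]/p.$$
We choose a uniformizer $\pi \in \Z_p[\mu_p]$ with $\pi^{p-1} = -p$. The
inverse different of $E$ is generated by $\pi/p$, so
$\langle b,c \rangle = p^{-1}\Tr_{E/\Q_p}(bc)$ is a perfect pairing of
$\pi\cO_E/\pi^p\cO_E$ and $\cO_E/p\cO_E$ with values in $\Fp$. If
$\log u = \sum_sb_sx^s$ with coefficients $b_s \in \pi\cO_E$ that tend to
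zero, then our relation reads
$$\textstyle\sum_s\langle b_s,\hat{c}(s) \rangle = 0.$$

We first let $u = \exp(bx^s)$ with $b \in \pi^2\cO_E$. This shows that
$\hat{c}(s) = g(s)\pi^{p-2}$ with $g(s) \in \Fp$. We next let $u$ be the
Artin--Hasse exponential of $\alpha\pi x^s$ with $\alpha \in W$. Its
logarithm is
$$\sum_{j \geqslant 0}p^{-j}(\alpha\pi x^s)^{p^j}
\equiv \alpha\pi x^s - \alpha^p\pi x^{ps} \mod \pi^p,$$
because $p^j - j(p-1) \geqslant p$ for $j \geqslant 2$. Since
$\langle \alpha\pi,\pi^{p-2} \rangle = \Tr_{k/\Fp}(\bar{\alpha})$, we find
that $\Tr_{k/\Fp}(\bar{\alpha})(g(s)-g(ps)) = 0$ for all $\alpha$. Hence,
$\hat{c}(s) = \hat{c}(ps)$.

If $p$ is odd, then $\hat{c}(p^{\nu}) = \sum_yc_y$ lies in both $\Fp$ and
$\Fp\pi^{p-2}$, so it is zero. If $p = 2$, then we have seen that
$\hat{c}(1) = 0$. In both cases, $\hat{c}(p^j) = 0$ for all
$j \geqslant 0$. Suppose that $l$ is the least level in which some $c_y$
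is non-zero. Then $\hat{c}(p^{l-1})$ is a non-trivial linear combination
of the primitive $p$th roots of unity. These form a basis of
$\Z_p[\mu_p]/p$, so this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cyclic}]
The completions of $\Z[C_n]$ at its singular maximal ideals have the form
$A = P/(x^{p^{\nu}}-1)$ with $P = W[[x-1]]$. Let $B$ be the normalization
of this ring. By~\eqref{topsequence}, Corollary~\ref{monogenic}, and~(S4),
the odd relative groups vanish if
$$H^2(\Fp(i)(P)) \to H^2(B[1/p],\mu_p^{\otimes i})$$
is surjective for all $i \geqslant 2$.

If $i \geqslant 3$, then the source is $H^2(P[1/p],\mu_p^{\otimes i})$
by~(S4). After extending scalars to $E$, the map is surjective by
Proposition~\ref{hilbert}, since $\mu_p \subset E$. The Galois group of
$E$ over $W[1/p]$ has order prime to $p$, so the claim follows by taking
invariants. If $i = 2$, then we apply the transfer $K_2(P') \to K_2(P)$.
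It is compatible with corestriction, which is surjective in this
situation. So $K_2(P)$ maps onto $H^2(B[1/p],\mu_p^{\otimes 2})$. As $P$
is local, $K_2(P)$ is generated by symbols of units, and their Galois
symbols lift to $H^2(\Fp(2)(P))$.

The order of the even groups is now given by Theorem~\ref{main}. Write
$n = p^{\nu}m$. The resultant of $x^{p^{j-1}}-1$ and the cyclotomic
polynomial of order $p^j$ is $\pm p^{p^{j-1}}$, so the index of
$\Z[C_{p^{\nu}}]$ in its maximal order is $p^{(p^{\nu}-1)/(p-1)}$. This
maximal order has $\nu+1$ primes over $p$, all with residue field $\Fp$.
The stated formula follows by extending scalars to the \'etale algebra
$\Z_p[C_m]$.
\end{proof}

\section{The assembly map}\label{assemblysection}

In this section, we prove Theorem~\ref{odd}. Let $\Pi = C_{p^{\nu}}$, let
$\hat{\Pi}$ be its group of characters with values in $\Cp$, and let $\cO$
be the ring of integers in $\Cp$. We abbreviate $\Q_p/\Z_p$ to
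$\Z/p^{\infty}$. By Suslin's theorem~\cite{suslin}, the $p$-completions of
$K(\cO)$ and $K(\Cp)$ are both equivalent to that of the connective
complex $K$-theory spectrum $ku$. Since $\Cp[\Pi] = \prod_{\hat{\Pi}}\Cp$,
the group $K_{2i}(\Cp[\Pi];\Z/p^{\infty})$ is the group of all maps
$f \colon \hat{\Pi} \to \Z/p^{\infty}(i)$.

\begin{prop}\label{assembly}
For $i \geqslant 0$, the assembly map identifies
$ku_{2i}(B\Pi;\Z/p^{\infty})$ with the group of polynomial maps
$\hat{\Pi} \to \Z/p^{\infty}(i)$ of degree at most $i$. This subgroup of
$K_{2i}(\Cp[\Pi];\Z/p^{\infty})$ is the image of
$K_{2i}(\cO[\Pi];\Z/p^{\infty})$.
\end{prop}

\begin{proof}
The assembly map takes a homology class $z$ to the map whose value at
$\omega \in \hat{\Pi}$ is the Kronecker pairing of $z$ with
$[\omega] \in ku^0(B\Pi)$. Let $J \subset \Z[\hat{\Pi}]$ be the
augmentation ideal. The polynomial maps of degree at most $i$ are those
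that annihilate $J^{i+1}$. The homology of $B\Pi$ with divisible
coefficients is concentrated in even degrees. So the skeleton filtration
of $ku_{2i}(B\Pi;\Z/p^{\infty})$ has graded pieces
$H_{2s}(B\Pi;\Z/p^{\infty})$ for $0 \leqslant s \leqslant i$, and a class
of filtration $2s$ annihilates $J^{s+1}$. If $\omega$ is faithful, then
$(\omega-1)^s \mapsto c_1(\omega)^s$ is an isomorphism of $J^s/J^{s+1}$
onto $H^{2s}(B\Pi;\Z)$. Hence, the induced map
$$H_{2s}(B\Pi;\Z/p^{\infty}) \to \Hom(J^s/J^{s+1},\Z/p^{\infty})$$
is an isomorphism, which proves the first statement.

For the second, it suffices to show that the assembly map for $\cO$ is
surjective on $\pi_{2i}(-;\Z/p^{\infty})$. The rings $\cO$ and $\cO[\Pi]$
are strictly henselian of residue characteristic $p$, so we may replace
$K$ by $\TC$ \cite[Theorem~C]{cmm}. We have
$\THH(\cO[\Pi]) = \THH(\cO) \otimes LB\Pi_+$, where the free loop space
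$LB\Pi$ has one component $L_g$ for each $g \in \Pi$, and where the
Frobenius takes $L_g$ to $L_{g^p}$; see~\cite{hnhandbook}. We filter this
cyclotomic spectrum by the order of $g$. On $\TC$, the inclusion of the
component with $g = 1$ induces the assembly map, since $\TC/p$ commutes
with colimits of connective cyclotomic spectra~\cite{cmm}. The Frobenius
is null on the other graded pieces. So the cofiber of the assembly map is,
after $p$-completion, an iterated extension of the spectra
$$\Sigma(\THH(\cO) \otimes L_{g+})_{h\T}, \qquad g \neq 1.$$

The space $(L_g)_{h\T}$ is the classifying space of the group
$(\Pi \times \mathbb{R})/\langle(g,-1)\rangle$, which is the product of a
circle and a finite cyclic group. Its homology with divisible coefficients
is therefore concentrated in even degrees. Moreover, $\THH_*(\cO)$ is a
polynomial ring over $\cO$ on a generator of degree $2$
\cite[Theorem~6.1]{bms}, so $\THH_*(\cO;\Z/p^{\infty})$ is divisible and
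concentrated in even degrees. It follows that the homotopy groups of the
cofiber with $\Z/p^{\infty}$-coefficients are concentrated in odd degrees.
This proves the surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{odd}]
Let $U$ be the kernel of the split surjection
$K_{2i-1}(\Z[\Pi]) \to K_{2i-1}(\Z)$. By Theorem~\ref{cyclic}, it is a
subgroup of finite index in
$\bigoplus_{l=1}^{\nu}K_{2i-1}(\Z[\zeta_{p^l}])$. By the theorems of
Quillen and Borel, it is finitely generated of rank $(p^{\nu}-1)/2$. It
remains to find its torsion subgroup.

The field $\Q(\zeta_{p^l})$ is totally imaginary. So the $e$-invariant
identifies the torsion subgroup of $K_{2i-1}(\Z[\zeta_{p^l}])$ with
$H^0(\Q(\zeta_{p^l}),\Q/\Z(i))$ \cite[Theorem~VI.8.2]{kbook}. The part of
this group of order prime to $p$ injects into the group $K_{2i-1}(\Fp)$ of
the residue field at $p$. Since the maps
$\Z[\Pi] \to \Z[\zeta_{p^l}] \to \Fp$ factor through the augmentation, we
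conclude that the torsion in $U$ is $p$-primary.

The group $K_{2i}(\Z[\Pi])$ is finite, so the $p$-primary torsion subgroup
of $K_{2i-1}(\Z[\Pi])$ is $K_{2i}(\Z[\Pi];\Z/p^{\infty})$. By what was
just said, the torsion subgroup of $U$ injects into
$K_{2i}(\Cp[\Pi];\Z/p^{\infty})$. A map $f$ in its image vanishes at the
trivial character. It satisfies $f(\omega^a) = a^if(\omega)$ for
$a \in \Z_p^{\times}$ by Galois invariance, and it is polynomial of degree
at most $i$ by Proposition~\ref{assembly}. So it belongs to
$P_i(p^{\nu})$, once we choose generators of $\hat{\Pi}$ and $\Z_p(1)$.

Conversely, an element $f \in P_i(p^{\nu})$ corresponds to a class
$z \in ku_{2i}(B\Pi;\Z/p^{\infty})$. The Adams operations preserve the
Kronecker pairing, so $z$ is fixed by $\psi^a$ for all
$a \in \Z_p^{\times}$. In particular, $z$ lies in
$\ell_{2i}(B\Pi;\Z/p^{\infty})$, where $\ell$ is the Adams summand. Let
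$a$ be a topological generator of $\Z_p^{\times}$. The connective image of
$J$ spectrum $j$ is the fiber of the map
$\theta \colon \ell \to \Sigma^{2p-2}\ell$ with
$v_1\theta = \psi^a - 1$. By Proposition~\ref{assembly}, multiplication by
$v_1$ is injective on the even groups $\ell_{2*}(B\Pi;\Z/p^{\infty})$. So
$\theta(z) = 0$, and $z$ lifts to $j_{2i}(B\Pi;\Z/p^{\infty})$.

Since $p$ is odd, the unit map of the $p$-completion of $K(\Z)$ factors
through $j$ \cite{mitchell}. The resulting map from $j$ to the
$p$-completion of $K(\Cp)$ is the standard one. Indeed, $j$ is connective
and is $K(1)$-locally the sphere, so such a map is determined by its value
on the unit. The assembly map for $\Z$ therefore takes the lift of $z$ to
a class in $K_{2i}(\Z[\Pi];\Z/p^{\infty})$ with image $f$. As $f$ vanishes
at the trivial character, the component of this class in $U$ also has
image $f$. This completes the proof.
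\end{proof}

\end{document}
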